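\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\CE}[1]{\ensuremath{(\mathrm{CE}_{#1})}}

\begin{document}

\title[Global strange attractors in tangles]{Global strange attractors\\ in heteroclinic and homoclinic tangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{34C28; 34C37; 37C40; 37D25; 37D45}
\keywords{Bykov network, tangles, strange attractors, SRB measures, logarithmic singularities}

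\begin{abstract}
We study unfoldings of a Bykov attractor in which the two-dimensional invariant manifolds of the saddle-foci meet transversely. When the twisting number is large, we prove that the whole heteroclinic tangle is a single strange attractor, for a set of parameters whose lower density at the bifurcation is close to one. The maximal invariant set in a fixed neighbourhood of the network is then transitive, contains both saddle-foci, and is the support of an SRB measure that describes Lebesgue almost every solution in the neighbourhood. The same holds for periodically forced figure-eight loops, including a Duffing equation. The return maps have logarithmic singularities, so the theory of rank-one attractors does not apply. We carry out a self-contained two-dimensional parameter exclusion for these maps, as called for by Takahasi and Wang.
\end{abstract}

\maketitle

\section{Introduction}

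Transverse intersections of invariant manifolds produce horseshoes. In a dissipative system these have zero volume, and they say nothing about a solution chosen at random. Experiments on forced oscillators often show much more, namely one chaotic attractor that fills the entire tangle \cite{GH}. In this article we prove that this picture is correct, for most parameters, in two classical configurations.

\subsection{Strange attractors in tangles}
A Bykov attractor is an attracting network formed by two saddle-foci, two one-dimensional connections and a sphere of connections. A perturbation may split the sphere in two ways. If the two-dimensional manifolds are pulled apart and the twisting number is large, Rodrigues \cite{R1} obtained SRB measures for a set of parameters of positive measure. His attractors are ``large'' in the sense of \cite{BST}, but they stay away from the equilibria.

If the manifolds cross, one finds horseshoes, tangencies and sinks \cite{LR1,LR2}. Tangencies give H\'enon-like attractors \cite{MV}, which occupy a minute part of the tangle. The same alternative occurs for periodically forced homoclinic loops \cite{WO,WOk}. Our subject is the fate of typical solutions in this second case.

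An attractor that fills a Bykov tangle contains saddle-foci. Pacifico, Rovella and Viana \cite{PRV} studied one-dimensional models of such \emph{spiral attractors} near homoclinic loops. They announced a theorem for flows whose proof, as far as we know, has not appeared. Theorem~\ref{B} provides persistent attractors of this kind in the heteroclinic setting.

\subsection{Rank-one theory and logarithmic singularities: an overview}
The analysis of H\'enon maps by Benedicks and Carleson \cite{BC} was followed by the construction of SRB measures \cite{BY}, the solution of the basin problem \cite{BV} and the theory of rank-one attractors \cite{WY1,WY2}. Other proofs are due to Takahasi \cite{Ta} and Berger \cite{Be}. These works concern maps with bounded derivatives. In a tangle, the singular limit of the return map is
\[
x\longmapsto x+a-K\ln|\Phi(x)|,
\]
where the Melnikov function $\Phi$ has zeros. Takahasi and Wang \cite{TW} proved non-uniform expansion for these circle maps when $K$ is large, and set a theory of the two-dimensional maps as their final goal.

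The closest statements to ours are in \cite[Proposition E]{R2} and \cite{RC}, where ``large'' strange attractors in tangles are approached through the singular limit. The conclusion of \cite{TW} is not stable under perturbation, however. Passing from the limit to the flow requires a parameter exclusion in dimension two, and we know of no earlier one for this class. We supply it, and we also determine the basin and the support of the SRB measure.

We do not construct a critical set. The new ingredient is Proposition~\ref{count}: the tangent vectors that matter fall into few classes, and any two vectors of a class behave as if they were tangent to one curve that moves slowly with the parameter. Several other ideas are borrowed. Contracted directions, binding and exclusion by large deviations come from \cite{BC}. Excluding parameters for a small number of representatives goes back to \cite{BC,WY1}. Our recurrence condition is in the spirit of \cite{Ts}, and our critical vectors are finite-time relatives of those in \cite{PRH}. Hyperbolic times are used as in \cite{ABV}, and the study of successive close returns follows the strategy of \cite{BV}.

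\subsection{Structure of the article}
Sections~\ref{s:pre} and~\ref{s:set} contain the definitions and hypotheses, and Section~\ref{s:res} the results. Section~\ref{s:th} collects estimates along orbits. The counting argument is in Section~\ref{s:count} and the parameter exclusion in Section~\ref{s:ex}. The theorems are proved in Sections~\ref{s:A}--\ref{s:C}. Section~\ref{s:end} gives explicit examples and some final remarks.

\section{Preliminaries}\label{s:pre}

\subsection{Strange attractors and SRB measures}
An \emph{unstable curve} of an injective surface map is a $C^1$ curve all of whose preimages exist and have exponentially decreasing diameters. An ergodic invariant probability with a positive Lyapunov exponent is an \emph{SRB measure} if it dominates a non-zero measure $\int\Leb_\gamma\,d\pi(\gamma)$, where $\pi$ is carried by unstable curves. By ergodicity, it is then equivalent to a measure of this form. For flows, pieces of weak unstable manifolds replace the curves. For smooth systems this is the usual absolute continuity of the conditional measures on unstable manifolds.

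Let $\mathcal U$ be a compact \emph{trapping region} of a three-dimensional flow $\varphi^t$, so that the vector field points inwards along $\partial\mathcal U$. Put $\Omega=\bigcap_{t\ge0}\varphi^t(\mathcal U)$.

\begin{definition}\label{global}
The set $\Omega$ is a \emph{global strange attractor} if it is the support of an ergodic SRB measure $\mu$ and, for Lebesgue almost every $p\in\mathcal U$ and every continuous function $\phi$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\phi(\varphi^tp)\,dt=\int\phi\,d\mu,
\qquad
\liminf_{t\to\infty}\frac1t\ln\|D\varphi^t(p)\|>0 .
\]
\end{definition}

In this case $\Omega$ has a dense orbit, $\mu$ is the only physical measure in $\mathcal U$, and $\mathcal U$ contains no sink.

\subsection{Separatrix families}
Let $\TT$ be a finite disjoint union of copies of $\RR/2\pi\ZZ$. Fix $C^2$ maps $P:\TT\to\RR/2\pi\ZZ$ and $\Phi:\TT\to[-\frac12,\frac12]$, such that the zeros of $\Phi$ are simple and its critical points are nondegenerate. Let $K,\eps>0$, $\sigma\in(0,1]$, $\theta\ge1$ and $M=\TT\times[-\eps,\eps]$. A \emph{separatrix family} is a family of maps $F_a:M\setminus\{U=0\}\to M$, $a\in[0,2\pi]$, of the form
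\begin{equation}\label{F}
F_a(x,y)=\big(a+P(x)+R-K_a\ln|U|,\ Y\big).
\end{equation}
Here $U$ is a $C^2$ function of $(a,x,y)$, the functions $R,Y$ are $C^2$ on $\{U\ne0\}$, and $K_a$ depends only on $a$. With derivatives taken in $(a,x,y)$, we assume:
\begin{description}
\item[(H1)] $\|U-\Phi\|_{C^2}\le\eps$ and $\|K_a-K\|_{C^2}\le\eps$.
\item[(H2)] $|D^jR|\le\eps|U|^{1-j}$ for $j=1,2$, and $|D^jY|\le\eps|U|^{1+\sigma-j}$ for $j=0,1,2$.
\item[(H3)] Each $F_a$ is injective, and $|\det DF_a|\ge(\eps|U|^\sigma)^\theta$.
\item[(H4)] Each component of $\{U\neq0\}$ is sent into one annulus of $M$. For any two annuli, some component in the first is sent into the second.
\end{description}

\subsection{Linearisation}\label{ss:lin}
We use Sternberg's theorem with parameters \cite{Tk,IY}. Suppose that a $C^\infty$ family of vector fields or diffeomorphisms has, at $\lambda=0$, a hyperbolic equilibrium or fixed point with non-resonant eigenvalues. Then, for each finite $r$ and all small $\lambda$, the family is linear in local coordinates that are jointly $C^r$ in the point and in $\lambda$. We take $r=5$.

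\section{Setting}\label{s:set}

\subsection{The organising centre}
Let $\dot p=f_\lambda(p)$ be a $C^\infty$ family of differential equations on $\mathbb S^3$. For $\lambda=0$ we assume:
\begin{description}
\item[(P1)] There are equilibria $O_1$, with eigenvalues $E_1$ and $-C_1\pm i\omega_1$, and $O_2$, with eigenvalues $-C_2$ and $E_2\pm i\omega_2$. Here $C_j>E_j>0$, $\omega_j>0$, and $C_j/E_j$ is irrational.
\item[(P2)] $W^u(O_2)\cup\{O_1\}=W^s(O_1)\cup\{O_2\}$ is a two-sphere.
\item[(P3)] Both branches of $W^u(O_1)$, one on each side of this sphere, lie in $W^s(O_2)$.
\end{description}
These connections form the \emph{Bykov attractor} $\Gamma$, which is asymptotically stable \cite{LR1}. By (P1) there are no resonances. Hence there are coordinates $(w,y)\in\mathbb C\times\RR$, with $|w|,|y|\le1$, in which the equations near $O_1$ and $O_2$ are
\[
\dot w=(-C_1+i\omega_1)w,\quad \dot y=E_1y
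\qquad\text{and}\qquad
\dot w=(E_2+i\omega_2)w,\quad\dot y=-C_2y .
\]
The eigenvalues may depend on $\lambda$. The walls $|w|=1$ are denoted by $\mathrm{In}(O_1)$ and $\mathrm{Out}(O_2)$, and have coordinates $(x,y)$ with $x=\arg w$.

\subsection{Perturbing term}
Let $(\Psi^1_\lambda,\Psi^2_\lambda):\mathrm{Out}(O_2)\to\mathrm{In}(O_1)$ be the transition along the sphere. Set
\[
P(x)=\Psi_0^1(x,0),\qquad \Phi(x)=\partial_\lambda\Psi^2_\lambda(x,0)\big|_{\lambda=0}.
\]
\begin{description}
\item[(P4)] The connections in (P3) persist. The transitions along them, between the discs $y=\pm1$, have the form $w\mapsto c_\pm(\lambda)w+O(|w|^2)$ with $c_\pm(\lambda)\in\mathbb C\setminus\{0\}$.
\item[(P5)] The function $\Phi$ changes sign, its zeros are simple and its critical points are nondegenerate.
\end{description}

\begin{remark}
In \cite{R1} the transitions in (P4) are the identity and $\Phi>0$. Under (P5), the manifolds $W^u(O_2)$ and $W^s(O_1)$ meet transversely for small $\lambda>0$. A rotational symmetry of order at least three about the one-dimensional connections forces (P4), provided that both foci turn in the same sense.
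\end{remark}

\subsection{Constants}
The saddle value and the \emph{twisting number}, evaluated at $\lambda=0$, are
\[
\delta=\frac{C_1C_2}{E_1E_2}>1,\qquad K_\omega=\frac{E_2\omega_1+C_1\omega_2}{E_1E_2}.
\]
We also put $\varsigma=10^{-8}$. No exponent has been optimised.

\section{Presentation of the results}\label{s:res}

\begin{maintheorem}\label{A}
Given $P$ and $\Phi$, there is $K_0$ such that the following holds for every separatrix family with $K\ge K_0$ and $\eps\le\eps_0(P,\Phi,K,\sigma,\theta)$. For $a$ outside a set of measure at most $2K^{-2\varsigma}$, the map $F_a$ has an ergodic SRB measure $\nu$ with these properties.
\begin{enumerate}
\item $\ln|U|\in L^1(\nu)$, and the top Lyapunov exponent of $\nu$ is $\ln K+O(1)$.
\item For Lebesgue almost every $z\in M$, the time averages of continuous functions and of $\ln|U|$ converge to their $\nu$-integrals, and $\frac1n\ln\|DF_a^n(z)\|$ converges to the top exponent.
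\item The support of $\nu$ contains every point that has an infinite backward orbit. If $\Phi$ has zeros, the support is the closure of $\bigcup_{n\ge0}F_a^n(\TT\times\{0\})$.
\end{enumerate}
\end{maintheorem}

The case $\Phi>0$ is allowed. So, for the return maps of \cite{R1}, the proportion of parameters with a strange attractor tends to one as $K_\omega\to\infty$. Our main application is to tangles.

\begin{maintheorem}\label{B}
Let $f_\lambda$ satisfy \textup{(P1)--(P5)}, and let $\mathcal U$ be a sufficiently small trapping neighbourhood of $\Gamma$. There is $K_0$, depending only on $P$ and $\Phi$, such that if $K_\omega\ge K_0$ then there is a set of parameters $\mathcal P$ with
\[
\liminf_{r\to0^+}\frac{\Leb(\mathcal P\cap[0,r])}{r}\ge1-K_\omega^{-\varsigma}
\]
and the following property. For $\lambda\in\mathcal P$, the maximal invariant set of $f_\lambda$ in $\mathcal U$ is a global strange attractor. It equals $\overline{W^u(O_2)}$ and contains both saddle-foci.
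\end{maintheorem}

The last result concerns the configuration that motivated \cite{TW}.

\begin{maintheorem}\label{C}
Let $X_0,X_1$ be $C^\infty$ planar vector fields. Assume that $X_0$ has a saddle with two homoclinic loops, whose eigenvalues $-C_1<0<E_1$ have irrational ratio $C_1/E_1>1$. Assume that $X_1$ is transverse to each loop at some point. For every large $\omega$ outside a discrete set, consider
\[
\dot q=X_0(q)+\lambda\sin(\omega t)\,X_1(q)
\]
as a flow on $\RR^2\times\mathbb S^1$, in a small trapping neighbourhood of the loops. For a set of $\lambda$ of lower density at least $1-(\omega/E_1)^{-\varsigma}$ at $0^+$, its maximal invariant set is a global strange attractor. It equals the closure of the unstable manifold of the periodic solution that continues the saddle.
\end{maintheorem}

\section{Theory of separatrix maps}\label{s:th}

\subsection{Notation}
Until the end of Section~\ref{s:A}, the positive constants $C,c$, and those implicit in $O$ and $\asymp$, depend only on $P$ and $\Phi$. We take $K$ large and then $\eps$ small. The symbol $o(1)$ denotes a quantity that tends to zero as $K\to\infty$, uniformly in everything else. We write $F=F_a$, $e_1=(1,0)$, $e_2=(0,1)$ and
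\[
\alpha=10^{-5},\qquad\beta=10^{-2},\qquad k_\eps=\tfrac18\log_K(1/\eps).
\]
Thus $k_\eps$ is as large as we wish. Put
\[
\ell=\frac{C_0K}{|U|},\qquad \kappa=\eps|U|^\sigma,\qquad A=\frac{U}{C_0K}\,DF,
\]
where $C_0\ge2$ is fixed so that $\|A\|\le1$. Differentiation of \eqref{F} gives three facts.
\begin{description}
\item[(F1)] $A$ extends to a Lipschitz function on $[0,2\pi]\times M$. The function $C_0A_{11}+\Phi'(x)$ has supremum and Lipschitz constant $O(1/K)$. For the other three entries both are $O(\eps)$. The second row of $A$ is $O(\kappa/\ell)$, and its derivatives are $O(\kappa)$.
\item[(F2)] The first derivatives in $(a,x,y)$ of the two components of $F$ are $O(\ell)$ and $O(\kappa)$. The second derivatives are $O(\ell/|U|)$ and $O(\kappa/|U|)$. Also $|\partial_aF|\le2/|U|$.
\item[(F3)] Along an arc $\gamma\subset\{U\ne0\}$, the oscillation of $\ln|U|$ is at most $C$ times the sum of the lengths of $\gamma$ and $F\gamma$.
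\end{description}

For a unit vector $v$ at $z$, define the \emph{normalised growth} $g=|Av|\le1$ and the \emph{defect} $d=C_0/(g|U|)$. Then
\[
K/d\le|DF\,v|=\ell g\le\ell\le Kd .
\]
Let $(z_i,v_i)$ be the orbit of $(z,v)$ in the unit tangent bundle, and set
\[
G_{i,j}=g_i\cdots g_{j-1},\qquad\Pi_{i,j}=d_i\cdots d_{j-1},\qquad G_j=G_{0,j},\qquad \Pi_j=\Pi_{0,j}.
\]
We put $d=\infty$ on $\{U=0\}$. If no initial vector is named, it is $e_1$. The product of $A$ along $n$ iterates is denoted by $A^{(n)}$.

To compare $(a,z,v)$ with $(\tilde a,\tilde z,\tilde v)$ we write $\hat a=\tilde a-a$, $\hat z=\tilde z-z=(\hat x,\hat y)$ and
\[
b=|\hat a|,\qquad \Delta=|\hat z|+b,\qquad N=|v\wedge\hat z|,\qquad\Theta=|v\wedge\tilde v|.
\]
Different annuli are at distance $4$. A prime on these quantities denotes their value after one iterate. We have
\begin{equation}\label{step}
\Delta'\le C\ell\Delta,\qquad|\tilde g-g|\le C(\Theta+\Delta),\qquad\Theta'\le\frac{C\eps}{g\tilde g}(\Theta+\Delta).
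\end{equation}
The first bound follows from (F2) if $\Delta\le c|U|$, and is trivial otherwise. The others follow from (F1) and
\[
|Av\wedge\tilde A\tilde v|\le|\det A|\,\Theta+|Av\wedge(\tilde A-A)\tilde v|.
\]
If $|\tilde U/U-1|\le\frac12$, the second rows of $A$ and $\tilde A$ differ by $O(\kappa\Delta)$, so $\eps$ may be replaced by $\kappa$ in \eqref{step}.

\subsection{Distortion}

\begin{lemma}\label{dist}
Given two orbits, put $D_0=\Delta_0+\Theta_0$ and $D_i=\Delta_i$ for $i\geq1$.
\begin{enumerate}
\item[(a)] If $\eta=\sum_{i<n}D_i\Pi_{i,n}^2\le c$, then
$\Theta_n+\sum_{i<n}\big(|\ln(\tilde g_i/g_i)|+|\ln(\tilde\ell_i/\ell_i)|\big)\le C\eta$.
\item[(b)] If $G_j\ge K^{-4j}$ for $j\le n$ and $\eta=\sum_{i<n}D_iK^{8(i+1)}\le c$, then $\sum_{i<n}|\ln(\tilde g_i/g_i)|\le C\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as $\tilde g_i\ge g_i/2$ for $i<j$, the bounds \eqref{step} give
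\[
\Theta_j+\Delta_j\le\sum_{i\le j}D_i(C\eps)^{j-i}G_{i,j}^{-2},
\qquad
|\tilde g_j/g_j-1|\le C\sum_{i\le j}D_i(C\eps)^{j-i}G_{i,j+1}^{-2}.
\]
In both cases the last expression, summed over $j<n$, is $O(\eta)$. This closes the induction. In case (a), one more use of \eqref{step} bounds $\Theta_n$, and $|\tilde U_i/U_i-1|\le C\Delta_id_i$. In particular the second orbit avoids $\{U=0\}$ before time $n$.
\end{proof}

\subsection{Contracted directions}
For $\zeta\in M$, let $\tau_n(\zeta)$ be the number for which $A^{(n)}(e_2-\tau_ne_1)$ is orthogonal to $A^{(n)}e_1$.

\begin{lemma}\label{stable}
Let $n\ge1$.
\begin{enumerate}
\item[(a)] If $G_j(\zeta)\ge K^{-4j}$ for $j\le n$, then $|\tau_n|\le\eps^{1/2}$. For $1\le j\le n$, both $|\tau_n-\tau_j|$ and $|DF^j(e_2-\tau_ne_1)|$ are at most $\eps^{j/2}$.
\item[(b)] The function $\tau_n$ is $1$-Lipschitz on the set of $(a,\zeta)$ with $\Pi_j\le K^j$ for $j\le n$.
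\item[(c)] If $G_j(\zeta)\ge K^{-3j}$ for $j\le n$, the integral curve $\Sigma_n$ of $e_2-\tau_ne_1$ through $\zeta$ runs from $y=-\eps$ to $y=\eps$. The length of $F^j\Sigma_n$ is at most $4\eps^{1+j/2}$ for $j\le n$. The oscillations along $\Sigma_n$ of $\ln g_j$ and $\ln\ell_j$, $j<n$, have sum at most $\eps^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $h_j=A^{(j)}e_1$. Then $A^{(j)}(e_2-\tau_je_1)=\det A^{(j)}\,h_j^\perp/G_j^2$, so
\[
\tau_{j+1}-\tau_j=\det A^{(j)}\,\frac{\langle A(\zeta_j)h_j^\perp,h_{j+1}\rangle}{G_j^2G_{j+1}^2},\qquad\tau_0=0 .
\]
By (F1), $\ell|\det A|\le C\eps$ and $|Ae_2|\le C\eps$. Summation gives (a).

On the set in (b), the point $\zeta_j$ is a $K^{3j}$-Lipschitz function of $(a,\zeta)$, by \eqref{step}. Both $\det A$ and $Ae_2$ are $C\eps$-Lipschitz. So the displayed term has Lipschitz constant at most $\eps^{\max(j,1)}K^{C(j+1)}$, and (b) follows.

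For (c), follow the integral curve inside the open set where $F^n$ is defined and $G_j>K^{-4j}$ for $1\le j\le n$. There (a) gives the length bounds, and Lemma~\ref{dist}(b) and (F3) give the oscillation bounds. These keep the curve in a compact part of the open set. Hence it crosses $M$.
\end{proof}

\subsection{Free vectors}

\begin{definition}
A \emph{history} is an orbit $(z_i,v_i)_{0\le i\le m}$, $m\ge0$, with $v_0=e_1$ and $G_{j,m}\ge K^{-(m-j)}$ for all $j<m$. Its endpoint, always taken together with the history, is a \emph{free vector}. Its \emph{age} is
\[
-\tfrac18\log_K\big(|y_0|\,\kappa_0\cdots\kappa_{m-1}\big)\in[k_\eps(m+1),\infty].
\]
A \emph{free curve} is the $F^m$-image of a horizontal segment whose points all give histories of length $m$. We require its horizontal extent to be at most $2\pi$.
\end{definition}

By (F1), a free vector has slope at most $\eps^{1/2}$. By \eqref{step}, curvatures along an orbit satisfy $\mathrm{curv}_{i+1}\le C\eps g_i^{-3}(1+\mathrm{curv}_i)$. A free curve is therefore a graph with $|y'|\le\eps^{1/2}$ and $|y''|\le1$. We measure its subsets by $dx$.

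\subsection{Good points and hyperbolic times}
A point $\zeta$ is \emph{$n$-good} if $\Pi_j\le K^{\alpha j}$ for $j\le n$. It is \emph{$n$-regular} if $\Pi_j\le K^{\beta j}$ and $\Pi_{j,n}\le K^{\beta(n-j)}$ for $j\le n$. Write $w_j=DF^j(\zeta)e_1$.

\begin{lemma}\label{linear}
Let $\zeta$ be $n$-regular for $F_a$, with $n\ge1$. There is $\chi=o(1)$, continuous in $\zeta$, with the following property. Given $(\tilde a,\tilde\zeta)$ with $\tilde\zeta-\zeta=(\hat x,\hat y)$, put $\mathcal L=\hat x+\tau_n\hat y+\chi\hat a$. Suppose that
\[
r\le1,\qquad |w_n|\,|\mathcal L|\le r,\qquad\Delta_0\le rK^{-0.6n}.
\]
Then $\Delta_j\le2rK^{-0.55(n-j)}$ for $j\le n$, and $\tilde\zeta_n-\zeta_n=\mathcal Lw_n+o(r)$. Moreover, Lemma~\ref{dist}(a) applies with $\eta=o(r)$.
\end{lemma}

\begin{proof}
Let $\xi_0=\tilde\zeta-\zeta$ and $\xi_{j+1}=DF(\zeta_j)\xi_j+\partial_aF(\zeta_j)\hat a$. Write $\xi_j=c_jw_j+u_jv_j^\perp$. By (F1) and (F2), $|u_{j+1}|\le C\eps d_j(|u_j|+b)$. Hence $|u_j|\le C\eps K^{\beta j}\Delta_0$ for $j\ge1$. Using $|DFe_2|\le C\eps\ell$ when $j=0$, we obtain
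\[
|c_{j+1}-c_j|\le\frac{2d_jK^{\beta j}\Delta_0}{|w_{j+1}|}\le2K^{-(1-3\beta)(j+1)}\Delta_0 .
\]
So $c_n$ has the form $\mathcal L$, with $\chi=o(1)$, and
\[
|\xi_j-\mathcal Lw_j|\le2K^{4\beta j}\Delta_0=o(r)K^{-0.55n},\qquad|\mathcal Lw_j|\le rK^{-0.99(n-j)}.
\]
Assume the bound on $\Delta_i$ for $i<j$. Then $\Delta_i=o(|U_i|)$, and Taylor's formula gives
\[
|\tilde\zeta_j-\zeta_j-\xi_j|\le C\sum_{i<j}K^{j-i}\Pi_{i,n}^2\Delta_i^2
\le Cr^2K^{-(n-j)}\sum_{i<j}K^{-0.08(n-i)}=o(r)K^{-(n-j)}.
\]
This proves the bound on $\Delta_j$, and the other assertions follow.
\end{proof}

We call $n$ a \emph{hyperbolic time} of an $n$-good point $\zeta$ if $\Pi_{j,n}\le K^{\beta(n-j)/2}$ for $j<n$.

\begin{lemma}\label{hyp}
\textup{(a)} If $\zeta$ is $L$-good, at most $L/500$ of the times $1,\dots,L$ are not hyperbolic.

\textup{(b)} If $n$ is hyperbolic, the points $\zeta+ue_1$ with $|u|\le1/|w_n|$ are $n$-regular. The map $F^n$ sends this segment, with distortion $1+o(1)$, onto a free curve $\gamma_n(\zeta)$ that extends a distance $1+o(1)$ on each side of $\zeta_n$.
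\end{lemma}

\begin{proof}
Working from right to left, cover the non-hyperbolic times by disjoint intervals $(j,n]$ with $\Pi_{j,n}>K^{\beta(n-j)/2}$. Their total length is at most $2\alpha L/\beta$, which proves (a). Part (b) is Lemma~\ref{linear} with $r=1$.
\end{proof}

\section{Counting free vectors}\label{s:count}

We first compare two orbits over one step. No negative power of $|U|$ appears in the conclusion, and this is what lets us treat arbitrarily close approaches to the singularities.

\begin{lemma}\label{one}
Let $H\ge(K/g)^3$. If $\Delta\le1/H$, $|\tilde U/U-1|\le1/H$ and $\tilde g\ge g/2$, then
\[
\Delta\le H(\Delta'+N+b),\qquad N'\le\kappa H(N+b+\Delta'^2),\qquad\Theta'\le\kappa H(\Theta+\Delta).
\]
\end{lemma}

\begin{proof}
The last bound is \eqref{step}. Put $T=\langle\hat z,v\rangle$, so that $\Delta\le|T|+N+b$.

Suppose first that $\Delta\le cg|U|/K$. By (F2), $\hat z'=T\,DFv+u$, where $|u_1|\le C\ell e$, $|u_2|\le C\kappa e$ and $e=N+b+\Delta^2/|U|$. This vector has length less than one, so reduction modulo $2\pi$ plays no role. The second component of $v'$ is $O(\kappa/(\ell g))$. Hence $N'\le C\kappa e/g$ and $g|T|\le|U|\Delta'+Ce$. Absorbing the quadratic term,
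\[
\Delta\le Cg^{-1}(|U|\Delta'+N+b).
\]
If $|U|\Delta'\ge N+b$, then $\Delta^2/|U|\le Cg^{-2}\Delta'^2$. Otherwise $\Delta^2/|U|\le g\Delta\le C(N+b)$. The first two bounds follow.

Suppose now that $\Delta>cg|U|/K$. Then $|U|\le C(g/K)^2$. Since $g\le C|\nabla U\cdot v|+C|U|$, we have $|\nabla U\cdot v|\ge cg$. Taylor's formula for $U$ gives
\[
cg|T|\le|U|/H+C(N+b+\Delta^2).
\]
Both $|U|/H$ and $\Delta^2$ are $o(g\Delta)$, so $\Delta\le C(N+b)/g$. The heights of both images, and the second component of $v'$, are $O(\kappa|U|/g)$. Therefore $N'\le C\kappa|U|/g\le C\kappa Kg^{-3}(N+b)$.
\end{proof}

\begin{proposition}\label{count}
Let $k\ge1$. The free vectors of age at least $k$, of all the maps $F_a$ together, can be divided into at most $2^k$ classes so that any two in the same class and the same annulus satisfy
\begin{equation}\label{aligned}
N\le\Delta^2+b+K^{-2k},\qquad\Theta\le2\Delta+K^{-2k}.
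\end{equation}
\end{proposition}

\begin{proof}
\emph{Truncation.} Keep the longest final part of the history along which the product of the $\kappa_i$ exceeds $K^{-8k}$. Renumber its steps $0,\dots,l-1$, so that the free vector has index $l$. Let $\kappa_{-1}$ be the value of $\kappa$ at the preceding step, or the initial value of $|y|$ if there is no such step. Then
\[
\kappa_{-1}\kappa_0\cdots\kappa_{l-1}\le K^{-8k},\qquad l\le k/k_\eps,\qquad
\sum_{0\le i<l}\lfloor\ln|U_i|^{-1}\rfloor\le S:=\lfloor8k\sigma^{-1}\ln K\rfloor .
\]
At the preceding step $g\ge K^{-l-1}$, so in either case
\begin{equation}\label{init}
|y_0|+|v_0\wedge e_1|\le CK^{l+1}\kappa_{-1}.
\end{equation}

\emph{First list of data.} Record $l$ and the integers $h_i=\lceil\log_2g_i^{-1}\rceil$. Put $H_i=(2^{h_i}K)^3$, and note that $H_j\cdots H_{l-1}\le K^{7(l-j)}$. Record also the sign of $U_i$ and the integer $\lfloor2H_i\ln|U_i|^{-1}\rfloor$. For a given $l$ there are at most $K^{Cl}\binom{S+l}{l}$ lists. Two histories with the same list satisfy $|\tilde U_i/U_i-1|\le1/H_i$ and $\tilde g_i\ge g_i/2$.

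For $0\le i<l$, replace $\kappa_i$ by its supremum over the histories with this list, which at most doubles it. Define
\[
\rho_i=16\kappa_i^{1/2}H_i^3,\qquad Q_0=1,\qquad Q_{i+1}=\rho_i(1+Q_i).
\]
These numbers depend only on the list. If $l\ge1$, then $Q_l\le2\sum_{j\ge1}(16\eps^{1/2}K^{21})^j$. So $Q_l\le1$ in all cases.

\emph{Second list of data.} Let $t<t'$ be consecutive indices at which $Q\le1$, and put $B=H_t\cdots H_{t'-1}$. Record the cell containing $(a,z_t)$ in a grid whose cells have diameter at most $B^{-6-6/\sigma}$. For $t<i<t'$,
\[
1<Q_i\le\prod_{j=t}^{i-1}2\rho_j\le B^3\prod_{j=t}^{i-1}|U_j|^{\sigma/2}.
\]
Thus $Q_i\le B^3$ and $\prod_{j=t}^{i-1}|U_j|^{-1}\le B^{6/\sigma}$. By \eqref{step}, $\Delta_i\le B^{1+6/\sigma}\Delta_t$. Two histories with the same two lists therefore satisfy
\begin{equation}\label{close}
2H_i(1+Q_i)\Delta_i\le1\qquad(0\le i<l).
\end{equation}

The two lists define the classes. Choose $s>0$, depending only on $K$ and $\sigma$, so that $\sum_{l\ge0}\binom{S+l}ls^l=(1-s)^{-S-1}\le2^{k/2}$. For small $\eps$, the number of classes is at most
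\[
\sum_{l\le k/k_\eps}K^{Cl/\sigma}\binom{S+l}l\le(K^{C/\sigma}/s)^{k/k_\eps}\,2^{k/2}\le2^k .
\]

\emph{The estimates.} Take two histories in one class. Put $\mathcal E_0=K^{l+2}\max(\kappa_{-1},\tilde\kappa_{-1})$ and $\mathcal E_{i+1}=\rho_i\mathcal E_i$. We claim that
\begin{equation}\label{ind}
N_i\le Q_i(\Delta_i^2+b)+\mathcal E_i,\qquad\Theta_i\le Q_i(\Delta_i+Q_ib+\mathcal E_i).
\end{equation}
For $i=0$ this follows from \eqref{init}. Assume it for $i$, drop the index, and set $Z=(1+Q)b+\mathcal E$. Then $N+b\le Q\Delta^2+Z$. Lemma~\ref{one} and \eqref{close} give $\Delta\le2H(\Delta'+Z)$. Treating the cases $\Delta'\ge Z$ and $\Delta'<Z$ separately, and using \eqref{close} in the second, we find $Q\Delta^2\le16QH^2\Delta'^2+2Z$. Lemma~\ref{one} now yields
\[
N'\le16\kappa H^3\big((1+Q)\Delta'^2+Z\big),\qquad\Theta'\le3\kappa H^2(1+Q)(\Delta'+Z).
\]
Since $16\kappa H^3\le\rho$, $3\kappa H^2\le\min(\rho,\rho^2)$ and $\rho Z=Q_{i+1}b+\mathcal E_{i+1}$, this is \eqref{ind} for $i+1$.

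Finally, the product $\max(\kappa_{-1},\tilde\kappa_{-1})\kappa_0\cdots\kappa_{l-1}$ is bounded both by $2^lK^{-8k}$ and by $\eps^{l+1}$. Hence $\mathcal E_l\le(K^{26}\eps^{1/4})^{l+1}K^{-2k}\le K^{-2k}$. Together with $Q_l\le1$, this gives \eqref{aligned}.
\end{proof}

\section{Parameter exclusion}\label{s:ex}

A unit vector $(z,v)$ is \emph{$k$-critical} if $F^k(z)$ is defined and $G_j(z,v)\le K^{-2j/3}$ for $1\le j\le k$. We impose on the parameter the following conditions of Collet--Eckmann type.
\begin{description}
\item[\CE{k}] If $(z,v)$ is a $k$-critical free vector of age at least $k$, then $F(z)$ is $k$-good.
\end{description}

\subsection{The fold}
Let $\varrho(x)$ be the distance from $x$ to the critical set of $\Phi$. By (F1), a vector of slope at most one has $g\asymp\varrho$ whenever $\varrho\ge C/K$, and $g=O(\varrho+1/K)$ always. In particular, $1$-critical free vectors lie in the region $\varrho\le CK^{-2/3}$, where $|U|\asymp1$.

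Let $z$ lie in this region, let $|s|\le1$, and suppose that $\zeta=F(z)$ is $n$-good. Write $A(z)(1,s)=(f_1,f_2)$ and $q_n=f_1+\tau_n(\zeta)f_2$. By (F1) and Lemma~\ref{stable},
\begin{gather}
A^{(n+1)}(z)(1,s)=q_nA^{(n)}(\zeta)e_1+u,\qquad u\perp A^{(n)}(\zeta)e_1,\quad|u|\le\eps^{(n+1)/2},\label{q1}\\
C_0q_n+\Phi'(x)\quad\text{is $(C/K)$-Lipschitz in }(a,x,y,s).\label{q2}
\end{gather}

\subsection{Large deviations on free curves}

\begin{lemma}\label{part}
Let $1\le k\le\infty$ and assume \CE{j} for $j<k$. Let $\gamma$ be a free curve whose tangent vectors have age at least $k$. Up to a countable set, $\gamma$ is the disjoint union of:
\begin{enumerate}
\item a \emph{core of order $k$}, which has measure at most $K^{-k/2}$ and $k$-critical tangent vectors;
\item arcs $I$, with times $p=p(I)\ge1$, such that prolonging the histories by $p$ steps makes $F^pI$ a free curve.
\end{enumerate}
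The curves $F^iI$, $1\le i\le p$, have length at most $2$, and
\begin{equation}\label{sum}
\sum_I\sup_I\frac{\Pi_p^{1/4}}{|dx_p/dx|}\le C ,
\end{equation}
where $\Pi_p$ is computed along the tangent vectors of $\gamma$.
\end{lemma}

\begin{proof}
We cut arcs by the following rule. Let $\psi\geq0$ be monotone on an arc whose $F^p$-image is a graph. Starting from the end where $\psi$ is largest, cut the image into pieces of horizontal extent one, the last possibly shorter. Then
\begin{equation}\label{cut}
\sum_I\sup_I\psi\le\sup\psi+\int\psi\,|dx_p| .
\end{equation}

Let $I_1$ be the part of $\gamma$ where $\varrho\le cK^{-2/3}$. It consists of boundedly many intervals of $1$-critical vectors. Outside $I_1$ we have $g\ge K^{-1}$, and we take $p=1$. The quotient in \eqref{sum} is then comparable to $\psi=K^{-1}|U|^{3/4}\varrho^{-5/4}$. This function is comparable to a monotone one on each of boundedly many arcs, with the zeros of $U$ among their endpoints. Moreover $\sup\psi\le CK^{-1/6}$ and
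\[
\int\psi\,|dx_1|\le C\int(|U|\varrho)^{-1/4}dx\le C.
\]
By \eqref{cut}, these pieces contribute $O(1)$ to \eqref{sum}.

Inside each component of $I_1$ we construct nested intervals $I_p$, $p\le k$, of $p$-critical vectors, with $|I_p|\le CK^{-(2/3-\alpha)p}$. Suppose that $I_{p-1}$ has been constructed and is not empty. By \CE{p-1}, the points of $FI_{p-1}$ are $(p-1)$-good. So on $I_{p-1}$ we have
\[
K^i\le\ell_0\cdots\ell_{i-1}\le CK^{(1+\alpha)i}\quad(i\le p),\qquad|DF^iv|\le CK^{(1/3+\alpha)i}\quad(i<p).
\]
Hence $F^iI_{p-1}$ has length at most $CK^{-(1/3-2\alpha)(p-1)}$ for $i<p$. By Lemma~\ref{dist}(a), the function $G_{p-1}(F(z),e_1)$ is within a factor $2$ of a constant $G_*\ge K^{-\alpha p}$ on $I_{p-1}$. By \eqref{q2}, $q=q_{p-1}$ is monotone there, with difference quotients at least $c$ in modulus. Set
\[
I_p=\{x\in I_{p-1}:|q|\,G_*\le\tfrac14K^{-2p/3}\}.
\]
This interval has the required length, and its vectors are $p$-critical by \eqref{q1}.

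On the two components of $I_{p-1}\setminus I_p$ we have $G_p\asymp|q|G_*\ge\frac14K^{-2p/3}$. Thus $G_{j,p}=G_p/G_j\ge K^{-(p-j)}$ for $j<p$, and the vectors are free at time $p$. Also $\Pi_p\le CK^{(2/3+\alpha)p}\le K^{4p/5}$. The quotient in \eqref{sum} is therefore at most the monotone function $\psi=CK^{-4p/5}/(|q|G_*)$, and
\[
\sup\psi+\int\psi\,|dx_p|\le CK^{-2p/15}+CK^{(1/5+\alpha)p}|I_{p-1}|\le CK^{-p/8}.
\]
Apply \eqref{cut} and sum over $p$. The core is the union of the intervals $I_k$, and is a finite set if $k=\infty$.
\end{proof}

Apply the lemma again to each $F^pI$, and so on. Each application is a \emph{round}, and the order of the core may vary from one curve to another. Let $\gamma^{(m)}$ be the set of points that avoid the cores for $m$ rounds. These rounds last at least $m$ iterates, and $d\ge1$. Changing variables and using \eqref{sum} once per round, we obtain
\begin{gather}
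\int_{\gamma^{(m)}}\Pi_m^{1/4}\,dx\le C^m,\label{moment}\\
\Leb\{\text{points that fall at round $m$ into a core of order $k$}\}\le C^mK^{-k/2}.\label{lost}
\end{gather}
Under the hypotheses of Lemma~\ref{part}, with all cores of order $k$, it follows that
\begin{equation}\label{ldt}
\Leb\{z\in\gamma:\Pi_m>\tfrac12K^{\alpha m}\}\le C^m\big(K^{-\alpha m/4}+K^{-k/2}\big).
\end{equation}

\subsection{The excluded parameters}

\begin{proposition}\label{excl}
Let $\mathcal B_k$ be the set of parameters for which \CE{j} holds for $j<k$ and \CE{k} fails. Its outer measure is at most $K^{-\alpha k/500}$.
\end{proposition}

\begin{proof}
If $(z,v)$ is free and $1$-critical, the first coordinate of $F_a(z)$ is $a+x_*+O(K^{-1/3})$, where $x_*$ takes boundedly many values. The point $F_a(z)$ is $1$-good unless this coordinate is within $CK^{-\alpha}$ of a zero of $\Phi\Phi'$. This settles $k=1$.

Let $k\ge2$ and $r_0=K^{-k/20}$. For each $a\in\mathcal B_k$ choose a \emph{witness}, that is, a vector $(z,v)$ violating \CE{k}. Then $\zeta=F_a(z)$ is $(k-1)$-good but not $k$-good. By Lemma~\ref{hyp}(a), $\zeta$ has a hyperbolic time $n=k-m$ with
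\[
k/100\le m\le1+k/40,\qquad n\ge k/2 .
\]
Group the witnesses by their class in Proposition~\ref{count}, by the nearest critical point of $\Phi$, by $n$, and by the power $W$ of $2$ with $W\le|w_n|<2W$. There are at most $C^k\ln K$ groups. Fix a group and a parameter interval $J$ of length $1/(100W)$. We consider only witnesses of this group with parameter in $J$.

\emph{Step 1: the position at time $n$ determines the parameter.} Take two witnesses and put $t=K^{-(2/3-\alpha)k}$. By \eqref{q1}, both have $|q_{k-1}|\le Ct$. Their distance $\Delta$ is $o(1)$, so \eqref{aligned} gives $\Delta+\Theta\le C(|\hat x|+b+K^{-2k})$. Since $|\Phi''|\ge c$ near the critical point, \eqref{q2} and \eqref{aligned} imply
\[
|\hat x|\le C(t+b/K),\qquad\Delta\le C(t+b),\qquad N\le C(t^2+b).
\]
In this region $\partial_x^2F=O(K)$. The other second derivatives, $\partial_yF$ and $\partial_aF-e_1$ are $O(\eps K)$. If $s$ is the slope of $v$, it follows that
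\begin{equation}\label{value}
\tilde\zeta-\zeta=\hat x\,V+\hat a\,e_1+O(Kt^2+b/K),\qquad V=DF(z)(1,s).
\end{equation}
As $v$ is $k$-critical and $n<k$, we have $|V|\le CK^{1/3}$ and
\[
|w_n|\,|V_1+\tau_nV_2|\le|DF^{n+1}(z)(1,s)|\le CK^{(1/3+\alpha)k}.
\]
Let $\mathcal L$ be the quantity of Lemma~\ref{linear} for $(\tilde a,\tilde\zeta)$ relative to $(a,\zeta)$. From \eqref{value} and $k/2\le n\le k-1$ we get
\begin{gather*}
|w_n|\,|\mathcal L-\hat a|\le CK^{-(1/3-3\alpha)k}+o(Wb)=o(r_0+Wb),\\
|\tilde\zeta-\zeta|+b+W^{-1}\le C(K^{1/3}t+K^{-0.99n})=o(r_0K^{-0.6n}).
\end{gather*}
Lemma~\ref{linear}, with $r=\max(r_0,2|w_n|b)\le1/25$, now gives
\begin{equation}\label{trans}
\tilde\zeta_n-\zeta_n=\hat a\,w_n+o(r_0+Wb).
\end{equation}
The vector $w_n$ is almost horizontal, since it is free.

\emph{Step 2: freezing the parameter.} Keep $(a,\zeta)$ fixed and let $\gamma=\gamma_n(\zeta)$. This is a free curve for $F_a$, of age at least $k_\eps n\ge k$. Replace the base point $\zeta$ by $\zeta+ue_1$, with $|u|\le1/(2|w_n|)$. By Lemma~\ref{stable}(b) and $\chi=o(1)$, this changes $\mathcal L$ into $\mathcal L-u+o(1/W)$. By continuity, the new value vanishes for some $u$. Lemma~\ref{linear} at that base point, with $r=r_0$, shows that $(\tilde\zeta_n,\tilde v_n)$ is within $o(r_0)$ of a tangent vector of $\gamma$, away from the ends of $\gamma$. Also $b=o(r_0)$.

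Take a point of $\gamma$ at horizontal distance at most $r_0$ from $\tilde\zeta_n$, and suppose that its tangent vector has $\Pi_m\le\frac12K^{\alpha m}$ under $F_a$. Compare it with $(\tilde a,\tilde\zeta_n,\tilde v_n)$. By \eqref{step}, Lemma~\ref{dist}(a) applies with
\[
\eta\le C^mK^{m-1+3\alpha m}r_0=o(1).
\]
Then $\Pi_{n,k}(\tilde\zeta)\le K^{\alpha m}$, so $\tilde\zeta$ is $k$-good, a contradiction. Thus all these points belong to the set in \eqref{ldt}. Since $a\in\mathcal B_k$, that set has measure at most $C^kK^{-\alpha k/400}$.

\emph{Step 3: counting.} Choose a maximal $(4r_0/W)$-separated set among the parameters under consideration. By \eqref{trans}, the corresponding subarcs of $\gamma$, of radius $r_0$, are disjoint. Their number is at most $C^kK^{-\alpha k/400}/r_0$. So these parameters have outer measure at most $C^kK^{-\alpha k/400}|J|$. Summing over the intervals $J$ and over the groups proves the proposition.
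\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:A}

By Proposition~\ref{excl}, all the conditions \CE{k} hold outside a set of measure at most $2K^{-2\varsigma}$. Fix a parameter for which they hold. Let $\mathcal G$ be the compact set of points that are $n$-good for every $n$.

The circles of $\gamma_0=\TT\times\{0\}$ are free curves of infinite age. By \eqref{moment},
\begin{equation}\label{g0}
\int_{\gamma_0}\Pi_m^{1/4}\,dx\le C^m,\qquad\Leb(\gamma_0\setminus\mathcal G)\le\sum_{m\ge1}C^mK^{-\alpha m/4}=o(1).
\end{equation}

\subsection{Almost every orbit becomes good}
The orbit of $(z,e_1)$ \emph{stalls at time $j$ with depth $k$} if $(z_j,v_j)$ is free and $k$-critical, and its age lies in $[k,2k]$.

\begin{lemma}\label{stall}
If the orbit stalls at time $j$ with depth $k$, then $j+1\le2k/k_\eps$ and $|\det DF^{j+1}(z)|\ge K^{-17\theta k}$. If the orbit of $(z_{j+1},e_1)$ stalls with depth $k'$, then $k'\ge k_\eps k/4$.
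\end{lemma}

\begin{proof}
The first bound follows from the definition of age. We have $\kappa_j\ge c\eps\ge c|y_0|$, so $\kappa_0\cdots\kappa_j\ge K^{-17k}$, and (H3) gives the second.

By \CE{k}, the point $z_{j+1}$ is $k$-good. If its orbit stalls at time $j'$, then $k'\ge k_\eps(j'+1)/2\ge j'+1$. Hence $\Pi_{2j'+1}(z_{j+1})\ge K^{2(j'+1)/3}$. This forces $2j'+1>k$, and the last bound follows.
\end{proof}

\begin{lemma}\label{ae}
For Lebesgue almost every $z\in M$ there is $T$ with
\begin{equation}\label{limsup}
\limsup_{m\to\infty}\tfrac1m\ln\Pi_m(F^Tz,e_1)\le C,
\end{equation}
and the orbit of $z$ enters $\mathcal G$. Almost every point of $\gamma_0$ enters $\mathcal G$ at a time when its iterated tangent vector has slope at most $\eps^{1/2}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{part} repeatedly to each horizontal circle, making the choices measurably in $y$. On each curve, take as the order of the core the integer part of the infimum of the ages. By \eqref{moment} and the Borel--Cantelli lemma, almost every point that avoids all cores satisfies \eqref{limsup} with $T=0$. This includes almost every point of $\gamma_0$.

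Let $\mathcal Z_k\subset M$ be the set of points that fall into a core of order $k$. By (F3), the age varies by $O(j)$ along a curve reached at time $j$, while it is at least $k_\eps(j+1)$. So the points of $\mathcal Z_k$ stall with depth $k$, within $k$ rounds. By \eqref{lost}, the area of $\mathcal Z_k$ is at most $K^{-k/3}$.

Whenever a point falls into a core, restart the procedure from its next iterate. Suppose that this happens infinitely often, with orders $k_1,k_2,\dots$. By Lemma~\ref{stall}, the $i$th run starts at a time $T\le k_i$, and for $i\ge2$
\[
|\det DF^T(z)|\ge K^{-34\theta k_{i-1}}\ge K^{-k_i/6}.
\]
Thus, for infinitely many $k$, the point $z$ belongs to
\[
\bigcup_{T\le k}\big\{z:F^Tz\in\mathcal Z_k,\ |\det DF^T(z)|\ge K^{-k/6}\big\}.
\]
Since $F$ is injective, this set has area at most $(k+1)K^{-k/6}$. Hence almost every point has a last run. Preimages of null sets are null, so \eqref{limsup} follows.

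Along an orbit satisfying \eqref{limsup}, the sequence $\Pi_mK^{-\alpha m/4}$ attains its maximum, say at $i$. Then $g_i\ge K^{-1}$, so $v_{i+1}$ has slope at most $\eps^{1/2}$. Also $\Pi_{i+1,i+1+j}\le K^{\alpha j/2}$ for all $j\ge1$. By Lemma~\ref{dist}(b), replacing $v_{i+1}$ by $e_1$ changes these products by a factor at most $2$. So $z_{i+1}\in\mathcal G$.
\end{proof}

\subsection{A zero--one law}
For $\zeta\in\mathcal G$, a subsequence of the curves $\Sigma_n$ of Lemma~\ref{stable} converges to an integral curve of $e_2-\tau_\infty e_1$, where $\tau_\infty=\lim\tau_n$. We call it the \emph{stable curve} of $\zeta$, and denote by $\mathcal S$ the union of these curves. By Lemma~\ref{stable}, the existence and the values of the limits in Theorem~\ref{A}(2) are constant along each stable curve.

Extend $\tau_\infty$ from $\mathcal S$ to a $1$-Lipschitz function on $M$ bounded by $\eps^{1/2}$. The stable curves are then leaves of a Lipschitz foliation. Its holonomies between graphs of slope at most one distort $dx$ by a factor at most $2$.

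We also need a covering property. A graph of slope at most one and horizontal extent at least one has a subarc of length $c$ on which $|\Phi\Phi'|\ge c$. The image of this subarc winds at least twice around an annulus. By (H4), one more iterate gives arcs winding twice around every annulus. All these arcs have slope at most one, and $F$ is $CK$-Lipschitz on the subarcs used.

Call a Borel set \emph{saturated} if it is completely invariant and contains every stable curve that it meets.

\begin{lemma}\label{zeroone}
A saturated set $E$ of positive area has full area. It also has full length in $\gamma_0$, and in $\gamma\cap\mathcal S$ for every graph $\gamma$ of slope at most one.
\end{lemma}

\begin{proof}
By Lemma~\ref{ae}, $E\cap\mathcal G$ has positive area. So some $\zeta\in\mathcal G$ is a density point of $E$ along its horizontal circle. By Lemma~\ref{hyp}, the measure of $\gamma_n(\zeta)\setminus E$ tends to zero along the hyperbolic times of $\zeta$. The covering property and the holonomy bound show that $\mathcal S\setminus E$ has zero length in every graph of slope at most one. In particular $\mathcal G\setminus E$ has zero area. Lemma~\ref{ae} completes the proof.
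\end{proof}

\subsection{The SRB measure}
Let $m_0$ be normalised length on $\gamma_0$, and let $\nu$ be a limit point of $\nu_L=\frac1L\sum_{n=1}^LF^n_*m_0$. By \eqref{g0} and Jensen's inequality, $\int|\ln|U||\,d\nu_L\le C$. Hence $\ln|U|\in L^1(\nu)$. So $F$ is continuous $\nu$-almost everywhere, and $\nu$ is invariant.

For each $n$, consider the points of $\gamma_0\cap\mathcal G$ for which $n$ is hyperbolic. Vitali's lemma selects disjoint segments from Lemma~\ref{hyp}(b) whose total length is at least a fifth of the measure of this set. By Lemma~\ref{hyp} and \eqref{g0},
\[
\nu_L\ge\int\Leb_\gamma\,d\pi_L(\gamma),
\]
where $\pi_L$ has mass at least $c$ and is carried by curves $\gamma_n(\zeta)$. These curves form a relatively compact family in the $C^1$ topology. For $j\le n$ they satisfy
\begin{equation}\label{back}
\operatorname{diam}F^{-j}\gamma\le4K^{-j/2},\qquad\prod_{i=1}^j|U\circ F^{-i}|\ge K^{-j}\quad\text{on }\gamma .
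\end{equation}
For each $j$ these conditions are closed, and the $\pi_L$-mass of the curves with $n<j$ tends to zero. In the limit, $\nu$ dominates a non-zero measure $\nu_0=\int\Leb_\gamma\,d\pi$, where $\pi$ is carried by curves that satisfy \eqref{back} for all $j$. They are unstable curves. They are also graphs of slope at most one and horizontal extent at least one, so by \eqref{g0} they meet $\mathcal S$ in positive length.

A saturated set of full $\nu$-measure has full length in one of these curves. It therefore has positive area, and so full area. Apply this to the set where the time averages of all continuous functions converge. Lemma~\ref{zeroone}, applied to the sublevel sets of these averages, shows that almost every point is generic for one and the same measure. Its basin has full length in $\gamma_0$, so by dominated convergence this measure is $\nu$. The basin also has positive $\nu_0$-measure. Since $\nu$-almost every point is generic for an ergodic measure, $\nu$ is ergodic.

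By the theorems of Birkhoff and Kingman, the saturated set described in (2) has full $\nu$-measure. Hence it has full area. Finally,
\[
K^m/\Pi_m\le\|DF^m\|\le K^m\Pi_m,
\]
so \eqref{limsup} shows that the exponent is $\ln K+O(1)$. This proves (1) and (2), and $\nu$ is an SRB measure.

\subsection{The support}
The set $\supp\nu$ is forward invariant and contains one of the curves above. It therefore contains arcs winding twice around every annulus. If $\Phi$ has zeros, these arcs cross $\{U=0\}$, and their images spiral onto all of $\gamma_0$. So $\supp\nu$ contains every $F^n\gamma_0$. By the construction of $\nu$, it is the closure of their union.

Now let $z$ have preimages $z_{-j}$ for all $j$. Suppose that
\begin{equation}\label{fw}
G_j(z_{-t-n},e_1)\ge K^{-3j}\qquad(j\le n).
\end{equation}
The curve $\Sigma_n$ through $z_{-t-n}$ meets $\supp\nu$, so $z_{-t}$ is within $4\eps^{1+n/2}$ of $\supp\nu$. It is therefore enough to obtain \eqref{fw} for one $t\geq0$ and arbitrarily large $n$.

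Start from $(z_{-L},e_1)$, and let $L-t$ be an index maximising $K^{2j/3}G_j$ over $0\le j\le L$. The vector at $z_{-t}$ is free and $t$-critical. If its age is less than $t$, the orbit stalls there with depth at most $L$, and we restart from $(z_{-t+1},e_1)$. By Lemma~\ref{stall} the depths at least double, so the restarts use at most $4L/k_\eps$ iterates in all. We end with a starting point $z_{-L'}$, where $L'\ge L/2$, and with an age at least $t$.

If $t$ is unbounded as $L\to\infty$, then \CE{t} shows that $z_{-t+1}$ is $t$-good. This gives arbitrarily long segments as in \eqref{fw} that end at $z$.

Otherwise we may keep $t$ fixed while $n'=L'-t\to\infty$. Let $i$ minimise $K^jG_j$ over $0\le j\le n'$. Then $K^{-2n'/3}\le G_{n'}\le G_i\le K^{-i}$, so $i\le2n'/3$. Also $G_{i,j}\ge K^{-(j-i)}$ for $i\le j\le n'$. As in Lemma~\ref{ae}, we may replace the vector at index $i+1$ by $e_1$. This gives \eqref{fw} with $n=n'-i-1\to\infty$, and completes the proof of Theorem~\ref{A}. \qed

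\section{Proof of Theorem \ref{B}}\label{s:B}

In this section constants may depend on the family $f_\lambda$. Rescaling $\lambda$, we assume that $|\Phi|\le\frac12$.

\subsection{Local and transition maps}
The passages near $O_1$ and $O_2$ are
\[
(x,y)\mapsto w=|y|^{C_1/E_1}e^{i(x-(\omega_1/E_1)\ln|y|)},\qquad
w\mapsto\Big(\arg w-\frac{\omega_2}{E_2}\ln|w|,\ \pm|w|^{C_2/E_2}\Big).
\]
Let $K(\lambda)$ and $\delta(\lambda)$ be the twisting number and saddle value of $f_\lambda$. By (P4), the map from $\mathrm{In}(O_1)\setminus\{y=0\}$ to $\mathrm{Out}(O_2)$ is
\begin{equation}\label{eta}
(x,y)\mapsto\Big(x+\xi_\pm(\lambda)-K(\lambda)\ln|y|+\psi_1,\ \pm b_\pm(\lambda)|y|^{\delta(\lambda)}(1+\psi_2)\Big),
\end{equation}
where $b_\pm>0$ and the sign is that of $y$. Since $C_1>E_1$, the functions $\psi_1,\psi_2$ and their derivatives up to order two in $(\lambda,x,\ln|y|)$ are $O(|y|)$. Multiplying the Jacobians of the three factors shows that the Jacobian of \eqref{eta} is comparable to $|y|^{\delta(\lambda)-1}$. The first return map to $\mathrm{Out}(O_2)$ is $\Psi_\lambda$ followed by \eqref{eta}.

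\subsection{Change of coordinates}
Put $K=K_\omega$, $\sigma=\min\{1,(\delta-1)/2\}$ and $\lambda_n=e^{-2\pi n/K}$. On $[\lambda_{n+1},\lambda_n]$ write
\[
\lambda=\lambda_ne^{-a/K},\qquad y=\lambda^{1+\sigma}\bar y,\qquad U=\lambda^{-1}\Psi^2_\lambda(x,y),\qquad\eps=\lambda_n^{\sigma/2}.
\]
Then $-K\ln\lambda=a$ modulo $2\pi$, and $\partial_a=-K^{-1}\lambda\partial_\lambda$. In the variables $(a,x,\bar y)$ the return map has the form \eqref{F}, with $K_a=K(\lambda)$ and
\[
R=\Psi_\lambda^1-P+\xi_\pm-(K(\lambda)-K)\ln\lambda+\psi_1,\qquad
Y=\pm b_\pm\lambda^{\delta(\lambda)-1-\sigma}|U|^{\delta(\lambda)}(1+\psi_2).
\]
We have $\|U-\Phi\|_{C^2}=O(\lambda^\sigma)$ and $\|K_a-K\|_{C^2}=O(\lambda)$. For the orders $j$ in (H2),
\[
|D^jR|=O(\lambda|\ln\lambda|\,|U|^{1-j}),\qquad|D^jY|=O(\lambda^\sigma|U|^{1+\sigma-j}).
\]
So (H1)--(H4) hold for large $n$, with $\theta=2\delta/\sigma$. Theorem~\ref{A} excludes a proportion at most $K^{-2\varsigma}$ of each interval $[\lambda_{n+1},\lambda_n]$. Since $\lambda_n\le2\lambda_{n+1}$, the remaining set $\mathcal P$ has the stated lower density.

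\subsection{From the return map to the flow}\label{ss:flow}
Let $\lambda\in\mathcal P$ be small. A solution in $\mathcal U$ that does not converge to an equilibrium crosses $\mathrm{Out}(O_2)$ infinitely often. Successive heights satisfy $|y'|\le\max\{|y|/2,C\lambda^\delta\}$, and the band $|y|\le C\lambda^\delta$ lies in $M$. So almost every solution in $\mathcal U$ reaches a point of $M$ that satisfies Theorem~\ref{A}(2).

The return time is continuous off $\{U=0\}$ and comparable to $1+|\ln|U||$, with constants depending on $\lambda$. Hence $\nu$ suspends to an ergodic probability $\mu$. Convergence of the averages of $\ln|U|$ makes the return times uniformly integrable along typical orbits, and makes the $n$th return time $o(n)$. Both limits in Definition~\ref{global} now follow from Theorem~\ref{A}.

Let $\gamma$ satisfy \eqref{back} for all $j$. Its first $j$ backward returns take time $O(j)$. By \eqref{F} and \eqref{back}, both $z$ and $\ln|U|$ oscillate by $O(K^{-j/2})$ on $F^{-j}\gamma$. The linear equations near $O_1$ and $O_2$ then show that the backward solutions through $\gamma$ approach each other exponentially, up to a time shift. Thus $\gamma$ lies in a weak unstable manifold. For small $t_0$, the measure $\mu$ dominates a multiple of $\int_0^{t_0}\varphi^t_*\nu_0\,dt$. So $\mu$ is an SRB measure.

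A solution in $\Omega$ either lies in $W^u(O_1)\cup W^u(O_2)$, or crosses $\mathrm{Out}(O_2)$ infinitely often in backward time. In the second case the inequality for heights places all the crossings in $M$, and the solution lies in $\supp\mu$ by Theorem~\ref{A}(3). The circle $\gamma_0$ is the trace of the local unstable manifold of $O_2$, so the same statement gives $\supp\mu=\overline{W^u(O_2)}$. This set contains $W^u(O_1)$, because $W^u(O_2)$ crosses $W^s(O_1)$ transversely. Therefore $\Omega=\supp\mu=\overline{W^u(O_2)}$. \qed

\section{Proof of Theorem \ref{C}}\label{s:C}

Linearise the period map as in Subsection~\ref{ss:lin}, and spread the coordinates along the flow. Near the periodic solution the equations become $\dot u=E_1u$, $\dot y=-C_1y$, $\dot x=\omega$, with exponents depending on $\lambda$. The passage from the annuli $y=\pm1$ to the annuli $u=\pm1$ is
\[
(x,u)\mapsto\big(x-(\omega/E_1)\ln|u|,\ \pm|u|^{C_1/E_1}\big).
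\]
The sign of $u$ selects the annulus of arrival. This map replaces \eqref{eta}, and now $\TT$ consists of two circles.

At $\lambda=0$, the restrictions of the linearising coordinates to the invariant manifolds, and their transverse differentials along them, are unique up to constant factors. So they agree with those of an autonomous linearisation. Hence $P$ is a rotation on each circle. By Melnikov's formula \cite{GH}, on the loop $q_\pm(t)$ the function $\Phi$ is a non-zero constant times
\[
\int_\RR m_\pm(t)\sin(x+\omega t)\,dt,\qquad
m_\pm(t)=(X_0\wedge X_1)(q_\pm(t))\,\exp\Big(-\int_0^t\operatorname{div}X_0(q_\pm(s))\,ds\Big).
\]
The functions $m_\pm$ decay exponentially and are not identically zero. Their Fourier transforms are real analytic, and so vanish only on a discrete set.

For all other $\omega$, rotate each circle and multiply $U$ by a positive constant on each annulus, absorbing the resulting constants into $R$ and $Y$. This gives $P(x)=x$ and $\Phi(x)=\frac12\sin x$. These data do not depend on $\omega$, so $K=\omega/E_1$ exceeds $K_0$ for large $\omega$. Since $\Phi$ changes sign on both circles, (H4) holds. The rescaling and the suspension argument of Section~\ref{s:B} now apply, with the periodic solution in place of the equilibria. \qed

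\section{Examples and concluding remarks}\label{s:end}

\subsection{A polynomial vector field on the sphere}
Fix an irrational $\rho\in(0,1)$. On the unit sphere of $\mathbb C\times\RR^2$ consider
\[
\begin{aligned}
\dot w&=w(i\omega-v-\rho v^2),\\
\dot u&=u(v-\rho v^2)+\lambda v\operatorname{Re}w^3,\\
\dot v&=|w|^2-u^2+\rho v(|w|^2+u^2)-\lambda u\operatorname{Re}w^3 .
\end{aligned}
\]
The unperturbed field is of the type constructed by Aguiar \cite{Ag}. The equilibria $(0,0,\pm1)$ have $C_j=1+\rho$ and $E_j=1-\rho$. The sphere $u=0$ and the circle $w=0$ give (P2) and (P3), and $K_\omega=2\omega/(1-\rho)^2$. Averaging the linearising coordinates over the symmetry $w\mapsto e^{2\pi i/3}w$ gives (P4).

At $\lambda=0$ the field commutes with all rotations of $w$. As in Section~\ref{s:C}, $P$ is a rotation and $\Phi$ is a multiple of a translate of $\cos3x$. Its amplitude is proportional to the modulus of the Fourier transform, at $3\omega$, of
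\[
v|w|^3\exp\Big(-\int_0^t(v-\rho v^2)\,ds\Big)
\]
along a connection in $u=0$. This function does not depend on $\omega$, is not identically zero and decays exponentially. So Theorem~\ref{B} applies for all large $\omega$ outside a discrete set.

\subsection{A forced Duffing equation}
For small $c>0$ there is $\gamma(c)$ such that
\[
\ddot q+(c-\gamma(c)q^2)\dot q-q+q^3=\lambda\sin\omega t
\]
has a symmetric pair of homoclinic loops at $\lambda=0$ \cite{HR}. The saddle is dissipative, and the ratio of its eigenvalues is irrational for all but countably many $c$. For these values Theorem~\ref{C} applies.

\subsection{Concluding remarks}
Some exclusion of parameters is unavoidable, since tangles of this kind also produce sinks for parameters accumulating on $\lambda=0$ \cite{LR2,R2}. Our results show that, at large twisting number, sinks and small H\'enon-like attractors are confined to a small proportion of the parameters.

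The largeness of $K$ is used to beat the factor $C^m$ in \eqref{ldt}, and we make no claim for moderate twisting numbers. We have not studied rates of mixing. The homoclinic spiral attractors of \cite{PRV}, whose one-dimensional models have infinitely many critical points, also lie outside our hypotheses.

\end{document}
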